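\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\FillRad}{FillRad}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\centerline{\bf Square root bounds for constants in Gromov's systolic inequality}
\centerline{\bf and related results}
\vskip 0.7truecm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} We prove that every closed essential Riemannian manifold satisfies
$$\sys_1(M^n)\leq(0.968\sqrt n+1.169)\vol(M^n)^{1/n}.$$
The best previous constant, due to Nabutovsky, was linear in $n$. The order $\sqrt n$ is optimal, and our constant is within a factor of $4/\pi+o(1)$ of the value for the round projective space, which is conjectured to be extremal.

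We also obtain constants of the optimal order $\sqrt n$ in the bounds for the filling radius and the Urysohn width of a closed manifold in terms of its volume, and in Guth's theorem on volumes of balls. The proofs use Morse theory on a space of probability measures.

\vskip 0.7truecm

\section{Introduction.}

Gromov [Gr] proved that every closed Riemannian manifold satisfies $\FillRad(M^n)\leq c(n)\vol(M^n)^{1/n}$. He deduced that if $M^n$ is essential, then a similar inequality holds for $\sys_1(M^n)$, the least length of a non-contractible loop. Guth [Gu17] showed that the $(n-1)$-dimensional Urysohn width is bounded in the same way, and that it is enough to control the volumes of balls of one radius. Nabutovsky [N] established all of these results with constants linear in $n$.

Round spheres and projective spaces show that the constants grow at least as fast as $\sqrt n$, and this has been the expected answer (see [Gu10], [N]). We prove that it is the correct one. For the systolic inequality we also determine the coefficient of $\sqrt n$ up to a factor of $4/\pi$.

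We use neither isoperimetric inequalities nor induction on the dimension. We replace each point of $M^n$ by a small Gaussian measure, and consider all probability measures that are, for their entropy, about as concentrated as an $n$-dimensional Gaussian or better. The main observation is that these measures form a space of homotopy dimension at most $n-1$. Their entropy cannot exceed $\log\vol(M^n)$. This forces each of them to be located, on average, within distance $O(\sqrt n)\vol(M^n)^{1/n}$ of a point.

Besides elementary topology and Morse theory, including its version for finite group actions, the proofs use only the Gaussian Poincar\'e inequality. The width estimates for $n\leq2$ are quoted from [N].

\section{Results.}

\subsection{Definitions and historical context.}
A {\it Riemannian polyhedron} $X^n$ is a finite connected $n$-dimensional simplicial complex whose simplices carry smooth Riemannian metrics that agree on common faces. It has a length metric $d$ and an $n$-dimensional volume. It is {\it essential} if the classifying map $X^n\to K(\pi_1(X^n),1)$ is not homotopic to a map into the $(n-1)$-skeleton. All manifolds are connected, and $B(x,r)$ is an open metric ball.

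The Kuratowski embedding $M^n\to L^\infty(M^n)$ is the map $x\mapsto d(x,\cdot)$. The {\it filling radius} is the infimum of $r$ such that the fundamental class vanishes in the $r$-neighbourhood of the image. The {\it Alexandrov width} $UR_{n-1}(M^n)$ is the infimum of $r$ such that $M^n$ has a continuous map to an $(n-1)$-dimensional complex with every fibre inside a ball of radius $r$. Bounding the diameters of the fibres instead gives the {\it Urysohn width} $UW_{n-1}$. One has $\FillRad\leq\frac12UW_{n-1}\leq UR_{n-1}$ ([Gr]).

The constants in Gromov's proof, and in its simplification by Wenger [W], grow faster than exponentially. Guth [Gu10] obtained a linear systolic constant for tori by means of nearly minimal hypersurfaces. Nakamura [Nk] obtained the constant $(n!)^{1/n}$ for manifolds with a finite cover of maximal mod $2$ cup-length. After the work [LLNR], Papasoglu [P] found a hypersurface argument for the width of general spaces. Refining it, Nabutovsky [N] proved that
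\begin{equation}\label{nab}
UR_{n-1}(M^n)\leq(n!/2)^{1/n}\vol(M^n)^{1/n},\qquad
\sys_1(M^n)\leq2(n!/2)^{1/n}\vol(M^n)^{1/n},
\end{equation}
the second inequality for essential $M^n$. He also proved that $UR_{n-1}(M^n)<r$ if every point is the centre of a ball of some radius $t\leq r$ with volume less than $2t^n/n!$. To our knowledge these are the best previous general bounds in high dimensions (cf. [I]). Sharp estimates for balls in universal covers of surfaces were recently obtained in [CV].

It is conjectured that the round $\mathbb RP^n$ maximizes $\sys_1/\vol^{1/n}$ among essential manifolds (see [Pe]). By Stirling's formula, its ratio is $(\pi+o(1))\sqrt{n/(2\pi e)}$.

Several ingredients below have known sources. Maps into spaces of measures with the Fisher metric are central to the work of Besson, Courtois and Gallot [BCG]. Our free energy and our two measures of concentration were suggested by Perelman's entropy [Per] and by the concentration of heat kernels under Ricci flow, proved by Hein and Naber [HN] and Bamler [B]. The basic estimate is a form of the Cram\'er--Rao inequality. Bounding homotopy dimension by Morse indices is the method of Andreotti and Frankel [AF]. Sublevel sets of the mean distance $E$ below are among the metric thickenings studied in [AMMW]. The passage to the systole adapts the lifting argument of Karasev and Schwarz presented in [N]. The passage to the width is a controlled version of Hopf's classical argument; compare Dranishnikov's work [D] on macroscopic dimension.

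\subsection{Results.}

\begin{theorem}\label{sys}
Every essential Riemannian polyhedron $X^n$, in particular every closed essential Riemannian manifold, satisfies
$$\sys_1(X^n)\leq\frac{4\sqrt n+2+2\sqrt2}{\sqrt{2\pi e}}\,\vol(X^n)^{1/n}\leq(0.968\sqrt n+1.169)\vol(X^n)^{1/n}.$$
\end{theorem}

This improves the systolic inequality in \eqref{nab} for every $n\geq3$. For $n\geq1400$ it gives $\sys_1\leq\sqrt n\,\vol^{1/n}$. Together with the example of $\mathbb RP^n$, it shows that the optimal systolic constant $c_n$ satisfies
$$\pi-o(1)\ \leq\ c_n\sqrt{2\pi e/n}\ \leq\ 4+o(1).$$

\begin{theorem}\label{fill}
Every closed Riemannian manifold $M^n$ satisfies
\begin{align}
\FillRad(M^n)&\leq\sqrt{\frac{2n}{\pi e}}\,\vol(M^n)^{1/n}<\frac{\sqrt n}2\vol(M^n)^{1/n},\label{fr}\\
UR_{n-1}(M^n)&\leq2\sqrt n\,\vol(M^n)^{1/n}.\label{ur}
\end{align}
\end{theorem}

\begin{theorem}\label{local}
Let $M^n$ be a closed Riemannian manifold and $r>0$. If every ball of radius $r$ in $M^n$ has volume at most $\big(\frac r{60\sqrt n}\big)^n$, then $UR_{n-1}(M^n)<r$.
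\end{theorem}

The unit sphere has $\vol^{1/n}=(1+o(1))\sqrt{2\pi e/n}$ and $\FillRad>\pi/4$ ([K]). So the order $\sqrt n$ is optimal in Theorems \ref{fill} and \ref{local} as well.

\medskip\noindent
{\bf Remark.} We do not prove that $\mathbb RP^n$ is extremal, even asymptotically: the gap between $\pi$ and $4$ remains. Our width estimates are for closed manifolds, and the radius in Theorem \ref{local} is fixed. We do not improve the versions in [N] for variable radii, for the width of polyhedra, or for Hausdorff content.

\section{Proof of Theorem \ref{sys} and inequality \eqref{fr}.}

Fix $n$. Consider a bounded metric space with a finite reference measure $\lambda$. For a probability measure $\mu\ll\lambda$ define the entropy and the entropy power by
$$H(\mu)=-\int\log\frac{d\mu}{d\lambda}\,d\mu,\qquad N(\mu)=\frac{e^{2H(\mu)/n}}{2\pi e}.$$
The entropy is concave and is at most the logarithm of the total mass of $\lambda$. Put
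$$u_\mu(z)=\int d(z,y)\,d\mu(y),\qquad E(\mu)=\int u_\mu\,d\mu,\qquad V(\mu)=\sup_f\Var_\mu f,$$
where $f$ runs over all $1$-Lipschitz functions. We measure the spread of $\mu$ by
$$S(\mu)=\max\Big\{V(\mu),\ \frac{E(\mu)^2}{4n}\Big\}.$$
Note that $d(z,z')\leq u_\mu(z)+u_\mu(z')$, and that $u_\mu(z)\leq E(\mu)$ for some $z$ in the support of $\mu$. For a Gaussian with covariance $t^2I$ in $\mathbb R^n$, the same formulas give $S=N=t^2$.

Now let $Y$ be a finite metric space with at least two points, and let the reference measure be given by weights $\nu(y)>0$. Let $P(Y)$ be the open simplex of strictly positive probability measures on $Y$. Tangent vectors are functions $v$ on $Y$ with zero sum. Primes denote derivatives in the affine structure of $P(Y)$. The {\it Fisher metric} is
$$-H''(v,w)=\sum_yv(y)w(y)/\mu(y).$$

The $1$-Lipschitz functions on $Y$ modulo constants form a convex polytope, and $\Var_\mu f$ is convex in $f$. Hence $S=\max\{S_1,\dots,S_J\}$ with $J\geq2$, where the $S_j$ are $E^2/(4n)$ and the variances of the vertices of this polytope. They are non-negative polynomials in $\mu$.

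\begin{lemma}\label{trace}
If $v_1,\dots,v_n$ are tangent vectors at $\mu$ that are orthonormal in the Fisher metric, then $\sum_iS_j''(v_i,v_i)\geq-2S(\mu)$ for every $j$.
\end{lemma}

\begin{proof}
The functions $a_i=v_i/\mu$ are orthonormal in $L^2(\mu)$ and orthogonal to the constants. By Bessel's inequality, every $1$-Lipschitz $f$ satisfies
\begin{equation}\label{bessel}
\sum_i\Big(\sum_yf(y)v_i(y)\Big)^2\leq\Var_\mu f\leq V(\mu).
\end{equation}
The second derivative of $\Var_\mu f$ in the direction $v$ is $-2(\sum_yf(y)v(y))^2$. This proves the lemma for the variances.

Next put $\phi_i(y)=\sum_{y'}d(y,y')v_i(y')$. Applying \eqref{bessel} to $f=d(y,\cdot)$ and integrating over $y$ gives $\sum_i\|\phi_i\|^2\leq V$, with norms taken in $L^2(\mu)$. Therefore
$$\sum_iE''(v_i,v_i)=2\sum_i\int a_i\phi_i\,d\mu\geq-2\sum_i\|\phi_i\|\geq-2\sqrt{nV}.$$
Since $(E^2/(4n))''\geq EE''/(2n)$, the required sum is at least $-2\cdot\frac E{2\sqrt n}\cdot\sqrt V\geq-2S$.
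\end{proof}

For $\kappa>0$ let
$$U_\kappa=\{\mu\in P(Y):\ S(\mu)<\kappa N(\mu)\}.$$
We allow a finite group $\Gamma$ to act on $Y$ by isometries preserving $\nu$. It is trivial except in the treatment of the width of non-orientable manifolds.

We use the following standard facts ([Wa]). On a manifold with a smooth $\Gamma$-action, invariant Morse functions are dense among invariant smooth functions. If an invariant Morse function is proper, bounded below, and has finitely many critical points, all of index at most $k$, then the manifold is $\Gamma$-homotopy equivalent to a finite $\Gamma$-CW complex of dimension at most $k$.

\begin{proposition}\label{morse}
Every compact set $K\subset U_\kappa$ is contained in an invariant open set $\Omega\subset U_\kappa$ that is $\Gamma$-homotopy equivalent to a finite $\Gamma$-CW complex of dimension at most $n-1$.
\end{proposition}

\begin{proof}
{\it Smoothing.} For large $p$ and small $\eta>0$ define invariant smooth functions
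$$S_*=\frac1p\log\sum_je^{pS_j},\qquad H_*=H+\eta\sum_y\log\mu(y),\qquad\Psi=\frac n2\log S_*-H_*.$$
We have $S_*\geq S$ and $H_*\leq H$. The form $-H_*''$ dominates the Fisher metric, and $S_*''$ dominates a convex combination of the $S_j''$. So for every Fisher-orthonormal $n$-tuple, Lemma \ref{trace} gives
\begin{equation}\label{tr}
-\sum_iH_*''(v_i,v_i)\geq n,\qquad\sum_iS_*''(v_i,v_i)\geq-2S_*.
\end{equation}

The set $U_\kappa$ is defined by $\frac n2\log S-H<c_0$, where $c_0=\frac n2\log\frac\kappa{2\pi e}$. Choose $p$ and $\eta$ so that $\Psi<c_0$ on $K$. Then choose a regular value $c$ of $\Psi$ with $\max_K\Psi<c<c_0$, and put $\Omega=\{\Psi<c\}$. Thus $K\subset\Omega\subset U_\kappa$. Since $S_*\geq p^{-1}\log J>0$, and $H_*\to-\infty$ at the boundary of the simplex, $\overline\Omega=\{\Psi\leq c\}$ is a compact subset of $P(Y)$.

{\it The function.} Consider the free energy
$$G(\mu,s)=\frac n2\Big(\frac{S_*(\mu)}s+\log s-1\Big)-H_*(\mu),\qquad\partial_sG=\frac n{2s}\Big(1-\frac{S_*(\mu)}s\Big).$$
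As $s$ runs from $S_*(\mu)$ to $\infty$, it increases strictly from $\Psi(\mu)$ to $\infty$. So for each $\mu\in\overline\Omega$ there is a unique $s(\mu)\geq S_*(\mu)$ with $G(\mu,s(\mu))=c$. The function $s$ is continuous on $\overline\Omega$ and equals $S_*$ on $\partial\Omega$. In $\Omega$ it is smooth and strictly greater than $S_*$, and
\begin{equation}\label{ds}
\partial_sG\cdot d(-s)=d_\mu G,\qquad\partial_sG>0.
\end{equation}

At a critical point of $s$, differentiating again gives
$$\partial_sG\cdot(-s)''=\frac n{2s}S_*''-H_*''.$$
By \eqref{tr}, the trace of the right-hand side on any $n$-dimensional subspace, taken in the Fisher metric, is at least $n(1-S_*/s)>0$. Hence the Hessian of $-s$ at a critical point has at most $n-1$ non-positive eigenvalues.

{\it The boundary.} The $1$-form $(d_\mu G)(\mu,s(\mu))$ is continuous on $\overline\Omega$. On $\partial\Omega$ it equals $d\Psi$, which does not vanish there. By \eqref{ds}, the function $-s$ has positive derivative along $\nabla\Psi$ on some collar $\{c'\leq\Psi<c\}$. Take a smooth non-decreasing function $\chi$ on $(-\infty,c)$ that vanishes on $(-\infty,c']$ and tends to $\infty$ at $c$.

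The function $-s+\chi(\Psi)$ is invariant, proper and bounded below on $\Omega$. Its critical points form a compact subset of $\{\Psi<c'\}$, where it coincides with $-s$. Having at most $n-1$ non-positive eigenvalues is an open condition. So a $C^2$-small, compactly supported, invariant perturbation is a Morse function with finitely many critical points, all of index at most $n-1$.
\end{proof}

The next lemma maps the given space into $U_\kappa$. It is here that we use that the metric is Riemannian and $n$-dimensional.

\begin{lemma}\label{gauss}
Let $X^n$ be a Riemannian polyhedron, $\kappa>1$ and $\epsilon>0$. There are a finite set $Y\subset X$, weights $\nu$ with $\nu(Y)<\vol(X)+\epsilon$, and a continuous map $x\mapsto\mu_x$ from $X$ to $U_\kappa\subset P(Y)$ such that $u_{\mu_x}(x)<\epsilon$ for all $x$.

If $X$ is a closed manifold, one can take $\nu(y)=\int\psi_y\,d\vol$ for a partition of unity with $\psi_y$ supported in $B(y,\epsilon)$. If a finite group $\Gamma$ acts on this manifold freely by isometries, all these choices can be made equivariant.
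\end{lemma}

\begin{proof}
Let $\gamma_A$ be the standard Gaussian measure on $\mathbb R^n$ conditioned on the open ball of radius $A$. As $A\to\infty$, we have $N(\gamma_A)\to1$ with respect to Lebesgue measure, and $\limsup E(\gamma_A)^2\leq2n$. The Gaussian Poincar\'e inequality says that a $1$-Lipschitz function has Gaussian variance at most $1$, so $\limsup V(\gamma_A)\leq1$. We can therefore fix $A$ and positive numbers $a,b$ with
$$S(\gamma_A)<a,\qquad N(\gamma_A)>b,\qquad a<\kappa b.$$

Let $\Sigma$ be the $(n-1)$-skeleton of $X$, or the empty set if $X$ is a closed Riemannian manifold. Let $t>0$ be small. If $d(x,\Sigma)\geq At$, let $g_x$ be the image of $\gamma_A$ under $\xi\mapsto\exp_x(t\xi)$. Uniformly in $x$ as $t\to0$, this map is injective on the ball of radius $A$, is $t(1+o(1))$-Lipschitz, and has Jacobian $t^n(1+o(1))$. So for small $t$ we have $S(g_x)\leq at^2$ and $N(g_x)\geq bt^2$, with $\vol$ as the reference measure.

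To deal with points near $\Sigma$, take a $t$-net $T\subset\Sigma$ with $O(t^{1-n})$ points. Use the reference measure
$$\lambda=\vol+Dt^n\sum_{y\in T}\delta_y,$$
where $D$ is a large constant independent of $t$. Its mass tends to $\vol(X)$ as $t\to0$. For $d(x,\Sigma)\leq2At$, a partition of unity gives a probability measure $\beta_x$ on $T\cap B(x,(2A+2)t)$ that depends continuously on $x$. Clearly $H(\beta_x)\geq\log(Dt^n)$. Choose a continuous function $\theta:X\to[0,1]$ equal to $1$ where $d(x,\Sigma)\leq At$ and to $0$ where $d(x,\Sigma)\geq2At$. Put
$$m_x=(1-\theta(x))g_x+\theta(x)\beta_x.$$

Both summands are supported in $B(x,(2A+2)t)$. Hence $S(m_x)\leq(a+C\theta(x))t^2$ for a constant $C$ depending only on $A$. Concavity of $H$ gives
$$N(m_x)\geq bt^2e^{k\theta(x)},\qquad k=\log\frac{D^{2/n}}{2\pi eb}.$$
Choose $D$ so that $k\geq C/a$. Then $S(m_x)\leq\frac abN(m_x)$ and $N(m_x)\geq bt^2$ for all $x$.

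Fix a small $t$, and then take $\delta$ much smaller than $t$. Choose a finite set $Y\subset X$ and a continuous partition of unity with $\psi_y$ supported in $B(y,\delta)$. Put $\nu(y)=\int\psi_y\,d\lambda$ and $\mu_x(y)=\int\psi_y\,dm_x$, and discard the points of weight zero. By Jensen's inequality $H(\mu_x)\geq H(m_x)$. Mass has moved by at most $\delta$, so $S(\mu_x)\leq S(m_x)+O(\delta)$. Thus $S(\mu_x)<\kappa N(\mu_x)$ for all $x$ if $\delta$ is small. Mixing in a sufficiently small multiple of the uniform measure on $Y$ preserves this inequality and puts $\mu_x$ in the open simplex. Finally, $u_{\mu_x}(x)<\epsilon$ if all the parameters are small enough.

For a closed manifold we have $\lambda=\vol$ and $m_x=g_x$. The construction is then equivariant as soon as $Y$ and $\{\psi_y\}$ are.
\end{proof}

\begin{definition}
An {\it $\epsilon$-model} of $X^n$ consists of a finite set $Y\subset X$, an open set $\Omega\subset P(Y)$ homotopy equivalent to a finite complex of dimension at most $n-1$, and a continuous map $X\to\Omega$, $x\mapsto\mu_x$, with $u_{\mu_x}(x)<\epsilon$. In the presence of a group $\Gamma$, the sets, the map and the homotopy equivalence are required to be equivariant.
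\end{definition}

\begin{proposition}\label{model}
Let $X^n$ be a Riemannian polyhedron, and let $\sigma>\vol(X)^{1/n}/\sqrt{2\pi e}$. For every $\epsilon>0$ there is an $\epsilon$-model of $X$ such that
$$V(\mu)<\sigma^2\quad\text{and}\quad E(\mu)<2\sqrt n\,\sigma\qquad\text{for all }\mu\in\Omega.$$
The same holds equivariantly for a closed manifold with a free isometric action of a finite group.
\end{proposition}

\begin{proof}
Apply Lemma \ref{gauss} with $\kappa$ close to $1$ and $\epsilon$ small. Then apply Proposition \ref{morse} to $K=\{\mu_x:x\in X\}$. On $\Omega$ we have $S<\kappa N\leq\kappa\,\nu(Y)^{2/n}/(2\pi e)<\sigma^2$.
\end{proof}

\begin{proof}[Proof of inequality \eqref{fr}]
Take the model given by Proposition \ref{model}, with $\epsilon<2\sqrt n\,\sigma$. For every $z\in M$ we have $\|u_\mu-d(z,\cdot)\|_\infty\leq u_\mu(z)$. So $\mu\mapsto u_\mu$ maps $\Omega$ into the $2\sqrt n\,\sigma$-neighbourhood of $M$ in $L^\infty(M)$. In this neighbourhood the Kuratowski embedding is linearly homotopic to $x\mapsto u_{\mu_x}$. The latter map factors through $\Omega$, which has no $n$-dimensional homology with any coefficients. Hence $\FillRad(M)\leq2\sqrt n\,\sigma$. Now let $\sigma$ tend to $\vol(M)^{1/n}/\sqrt{2\pi e}$.
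\end{proof}

Combining \eqref{fr} with Gromov's inequality $\sys_1\leq6\FillRad$ already gives the order $\sqrt n$ for essential manifolds. To gain a further factor of $3$ asymptotically, we use the bound on $V$ a second time.

\begin{lemma}\label{split}
Suppose that $\Var_\mu F\leq\sigma^2$, $\mu(F>0)\leq\frac23$ and $\mu(F<0)\leq\frac23$. Then $\int|F|\,d\mu\leq\sqrt2\,\sigma$.
\end{lemma}

\begin{proof}
We may assume that the mean $\bar F$ is non-negative. Put $q=\mu(F\leq0)\geq\frac13$ and $F_-=\max(-F,0)$. By the Cauchy--Schwarz inequality,
$$q\bar F+\int F_-\,d\mu=\int(\bar F-F)(1_{F\leq0}-q)\,d\mu\leq\sigma\sqrt{q(1-q)}.$$
Therefore $\int|F|\,d\mu=\bar F+2\int F_-\,d\mu\leq\max(1/q,2)\,\sigma\sqrt{q(1-q)}\leq\sqrt2\,\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sys}]
Let $L=\sys_1(X)$, and suppose that the inequality fails. Then there is $\sigma>\vol(X)^{1/n}/\sqrt{2\pi e}$ with
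$$L/2>2\sqrt n\,\sigma+(1+\sqrt2)\sigma.$$
Take the model given by Proposition \ref{model}, with $\epsilon<\sigma/4$. We will construct a principal $\pi_1(X)$-bundle over $\Omega$ whose pull-back to $X$ is the universal cover $\widetilde X$. It will follow that the classifying map of $X$ factors through $\Omega$ up to homotopy. By cellular approximation, $X$ is then not essential, a contradiction.

The open sets
$$O_z=\{\mu\in\Omega:\ u_\mu(z)<L/2-(1+\sqrt2)\sigma\},\qquad z\in Y,$$
cover $\Omega$. The balls of radius $L/2$ about different lifts of $z$ to $\widetilde X$ are disjoint. So $\widetilde X\to X$ has a continuous section $\ell_z$ over $B_z=B(z,L/2)$. On $B_z\cap B_{z'}$ we have $\ell_z=g_{zz'}\ell_{z'}$, where $g_{zz'}$ is a locally constant function with values in $\pi_1(X)$.

We claim that if $\mu\in O_z\cap O_{z'}$, then one level set of $g_{zz'}$ has $\mu$-measure greater than $\frac23$. Consider the $1$-Lipschitz function
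$$m(y)=\max\big\{0,\ L/2-\max(d(z,y),d(z',y))\big\},$$
which is positive exactly on $B_z\cap B_{z'}$. The functions $\xi=d(z,\cdot)-u_\mu(z)$ and $\xi'=d(z',\cdot)-u_\mu(z')$ have mean zero and variance at most $\sigma^2$. Thus $\int\max(\xi,\xi')\,d\mu=\frac12\int|\xi-\xi'|\,d\mu\leq\sigma$, and
\begin{equation}\label{m}
\int m\,d\mu\geq L/2-\max(u_\mu(z),u_\mu(z'))-\sigma>\sqrt2\,\sigma.
\end{equation}

Suppose that all level sets of $g_{zz'}$ have measure at most $\frac23$. Then they can be divided into two groups, each of total measure at most $\frac23$. Indeed, if some level set has measure at least $\frac13$, take it alone. Otherwise add level sets to the first group until its measure reaches $\frac13$ or none of positive measure remain. Let $F$ be $m$ on the first group, $-m$ on the second, and $0$ elsewhere. A path joining different level sets must pass through a zero of $m$. Since $X$ is a length space, $F$ is $1$-Lipschitz. Lemma \ref{split} now contradicts \eqref{m}, and the claim follows.

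Denote the value of $g_{zz'}$ on this level set by $g_{zz'}(\mu)$. It is unique, and it is locally constant in $\mu$. Three sets of measure greater than $\frac23$ have a common point, so
$$g_{zz'}(\mu)\,g_{z'z''}(\mu)=g_{zz''}(\mu)\qquad\text{on }O_z\cap O_{z'}\cap O_{z''}.$$
These transition functions define a principal $\pi_1(X)$-bundle over $\Omega$.

If $\mu_x\in O_z$, then $d(x,z)<L/2-(1+\sqrt2)\sigma+\epsilon$, so the connected ball $B(x,3\epsilon)$ lies in $B_z$. By Markov's inequality this ball has $\mu_x$-measure greater than $\frac23$. Hence $g_{zz'}(\mu_x)=g_{zz'}(x)$ whenever $\mu_x\in O_z\cap O_{z'}$. So the pull-back of the bundle is $\widetilde X$, as required.
\end{proof}

\section{Alexandrov width.}

A model provides a homotopy into an $(n-1)$-dimensional complex, but this homotopy may move points a long way. For closed manifolds we can recover control of the distances.

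Let $M^n$ be a closed Riemannian manifold. If it is orientable, orient it, put $\widehat M=M$, and let $\Gamma$ be trivial. Otherwise let $\widehat M$ be the orientation double cover, with $\Gamma=\mathbb Z/2$. In both cases a point $\hat z\in\widehat M$ determines a local orientation of $M$ at its projection $z$.

\begin{proposition}\label{hopf}
Let $n\geq3$ and $0<\epsilon<R$. If $\widehat M$ has a $\Gamma$-equivariant $\epsilon$-model with $E<R$ on $\Omega$, then $UR_{n-1}(M)\leq3R+5\epsilon$.
\end{proposition}

\begin{proof}
{\it Labels.} Call $\hat z\in\widehat M$ a {\it centre} of $\mu$ if $u_\mu(\hat z)<R$. Every $\mu\in\Omega$ has a centre. There is an equivariant homotopy $h:\widehat M\times[0,1]\to\Omega$ from $x\mapsto\mu_x$ to a composition $\widehat M\xrightarrow{a}Q\xrightarrow{b}\Omega$, where $Q$ is a finite $\Gamma$-CW complex of dimension at most $n-1$. Choose a fine open cover $\{W_i\}$ of $Q/\Gamma$ of multiplicity at most $n$, and points $z_i\in M$, with the following property: if $q\in Q$ lies over $W_i$, then some lift of $z_i$ is a centre of $b(q)$.

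Triangulate $M\times[0,1]$ so finely that:
\begin{itemize}
\item[(i)] the induced triangulation $T$ of $M=M\times\{0\}$ has mesh less than $\epsilon$;
\item[(ii)] $\|u_\mu-u_{\mu'}\|_\infty<\epsilon$ if $\mu,\mu'$ lie in the $h$-image of one lifted simplex;
\item[(iii)] the map $M\times\{1\}\to Q/\Gamma$ induced by $a$ sends the closed star of each vertex $w$ into some $W_{i(w)}$.
\end{itemize}
Label each vertex $\hat w$ of $\widehat M\times[0,1]$ by a centre $\hat z(\hat w)$ of $h(\hat w)$. This can be done equivariantly because $\Gamma$ acts freely on the vertices. Label each bottom vertex by itself, and each top vertex by a lift of $z_{i(w)}$. By (ii), adjacent vertices have labels at distance less than $2R+\epsilon$. By (iii), every $n$-simplex of $M\times\{1\}$ has two vertices whose labels project to the same point of $M$.

Let $\Delta$ be the full simplex whose vertices are the projected labels, and let $C_j$ be its groups of integer chains. The labelling defines a simplicial map $f:M\times[0,1]\to\Delta$. For a simplex $\tau$ of $T$, let $\Delta_\tau$ be the face of $\Delta$ spanned by the labels within distance $3R+3\epsilon$ of $\tau$. Then $f(\tau)\subset\Delta_\tau$, and $\Delta_\tau\subset\Delta_\alpha$ whenever $\tau\subset\alpha$.

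{\it The obstruction vanishes.} Let $\mathcal N\subset C^n(T;\mathbb Z)\otimes C_n$ be generated by the elements $\delta\tau^*\otimes\zeta$. Here $\tau$ is an $(n-1)$-simplex of $T$ with dual cochain $\tau^*$, and $\zeta$ is an $n$-simplex of $\Delta_\tau$. For each $z\in M$ fix an $n$-simplex of $T$ containing $z$. Let $[\hat z]$ be its dual cochain, for the orientation determined by $\hat z$.

Suppose that $\hat z$ and $\hat z'$ are joined by a path whose projection stays within $3R+2\epsilon$ of every vertex of $\zeta$. Following the path through a chain of adjacent $n$-simplices of $T$ shows that
\begin{equation}\label{move}
([\hat z]-[\hat z'])\otimes\zeta\in\mathcal N.
\end{equation}
This applies when $\hat z$, $\hat z'$ and the vertices of $\zeta$ all come from the labels of one lifted simplex. Indeed, every point of a shortest path from $\hat z$ to $\hat z'$ is within $\frac32(2R+\epsilon)$ of all these labels.

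For each $(n+1)$-simplex of $M\times[0,1]$ choose a lift $\hat\omega$, oriented as $\widehat M\times[0,1]$, and a vertex $\hat w$ of this lift. Let $\Theta\in C^n(T;\mathbb Z)\otimes C_{n+1}$ be the sum of the elements $[\hat z(\hat w)]\otimes f_\#\hat\omega$, where $\hat\omega$ is projected before applying $f$. Replacing the pair $(\hat\omega,\hat w)$ by the other lift changes the sign of both factors, so it does not change the term.

Now apply $1\otimes\partial$ to $\Theta$. By \eqref{move}, the two terms coming from an interior face cancel modulo $\mathcal N$. The top faces have degenerate images. The bottom faces contribute $\pm\sum_\alpha\alpha^*\otimes f_\#\alpha$ modulo $\mathcal N$, where $\alpha$ runs over the $n$-simplices of $T$. Thus
$$\sum_\alpha\alpha^*\otimes f_\#\alpha=\pm(1\otimes\partial)\Theta+\sum_\tau\delta\tau^*\otimes c_\tau$$
for some $n$-chains $c_\tau$ of $\Delta_\tau$. Applying $1\otimes\partial$ once more, we obtain
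\begin{equation}\label{obs}
\partial f_\#\alpha=\sum_\tau[\alpha:\tau]\,\partial c_\tau\qquad\text{for every }\alpha.
\end{equation}

{\it The map.} The $(n-1)$-skeleton of a simplex is $(n-2)$-connected, and $n\geq3$. By the Hurewicz theorem, its group $\pi_{n-1}$ is the group of simplicial $(n-1)$-cycles. Keep $f$ on the $(n-2)$-skeleton of $T$. On each $(n-1)$-simplex $\tau$, change it by the element $-\partial c_\tau\in\pi_{n-1}(\Delta_\tau^{(n-1)})$. By \eqref{obs}, the new map is null-homotopic in $\Delta_\alpha^{(n-1)}$ on the boundary of every $n$-simplex $\alpha$. So it extends to a map $M\to\Delta^{(n-1)}$ that sends each $\alpha$ into $\Delta_\alpha$. The fibre over an interior point of a face with a vertex $z$ lies in $B(z,3R+5\epsilon)$.
\end{proof}

\begin{proof}[Proof of inequality \eqref{ur}]
For $n\leq2$ this follows from \eqref{nab}. For $n\geq3$, apply Proposition \ref{model} to $\widehat M$, and then Proposition \ref{hopf}. Passing to the limit, we get
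$$UR_{n-1}(M)\leq3\sqrt{\frac{2n}{\pi e}}\,(2\vol(M))^{1/n}\leq2\sqrt n\,\vol(M)^{1/n}.\qedhere$$
\end{proof}

Under the hypothesis of Theorem \ref{local}, a measure could gain a lot of entropy by spreading a little mass far away. We prevent this by stretching the thin parts of $M$. Below, $|\cdot|$ denotes volume in the original metric.

\begin{lemma}\label{tame}
Suppose that all balls of radius $5$ in a closed Riemannian manifold $(M^n,g)$ have volume at most $v$. Then there is a smooth metric $g'\geq g$ whose distance $d'$ and volume $\vol'$ satisfy
$$\int_Me^{-4nd'(x,y)}\,d\vol'(y)\leq4v\qquad\text{for all }x\in M.$$
\end{lemma}

\begin{proof}
Define the $1$-Lipschitz function
$$\rho(x)=\inf_y\big\{(|B(y,2)|/v)^{1/n}+d(x,y)\big\}.$$
Taking $y=x$ shows that $\rho\leq1$. So only points with $d(x,y)\leq1$ matter in the infimum, and for them $B(x,1)\subset B(y,2)$. Hence
\begin{equation}\label{rho}
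|B(x,1)|\leq v\rho(x)^n\leq|B(x,2)|.
\end{equation}
We prove the estimate with $3v$ in place of $4v$ for the continuous metric $g'=\rho^{-2}g$. The lemma then follows by approximating $\rho$ from below by a smooth function.

The function $\log\rho$ is $1$-Lipschitz for $d'$. A path from $x$ to a point at $g$-distance at least $1$ has $g'$-length $l\geq\int_0^1dt/(\rho(x)+t)=\log(1+1/\rho(x))$. Therefore
\begin{equation}\label{step}
e^{-l}\leq\min\{\rho(x),\tfrac12\}.
\end{equation}

Fix $x$. On a $g'$-shortest path from $x$ to $y$, mark consecutive points $x=x_0,\dots,x_m$ with $d(x_j,x_{j+1})=1$ and $d(x_m,y)<1$. By \eqref{rho} and \eqref{step},
$$e^{-2nd'(x,y)}\leq2^{-nm}v^{-m}\prod_{j<m}|B(x_j,2)|.$$
Let $A_m(y)$ be the volume of the set of $(z_0,\dots,z_{m-1})\in M^m$ such that consecutive terms of $x,z_0,\dots,z_{m-1},y$ are at distance less than $5$. For $m=0$, let it be the indicator function of $B(x,5)$. The product above is at most $A_m(y)$, and $\int A_m\,d\vol\leq v^{m+1}$. Summing over $m$, we get
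$$\int_Me^{-2nd'(x,y)}\,d\vol(y)\leq\sum_{m\geq0}2^{-nm}v\leq2v.$$

Finally, $\rho(y)^{-n}\leq\rho(x)^{-n}e^{nd'(x,y)}$, and $e^{-d'(x,y)}\leq\rho(x)$ for $y\notin B(x,1)$ by \eqref{step}. Splitting the integral along $B(x,1)$ gives
$$\int_Me^{-4nd'(x,y)}\rho(y)^{-n}\,d\vol(y)\leq\frac{|B(x,1)|}{\rho(x)^n}+\int_Me^{-2nd'(x,y)}\,d\vol(y)\leq3v.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
For $n\leq2$ the theorem follows from the local result of [N] quoted in Section 2.1. Let $n\geq3$, and rescale so that $r=5$. Apply Lemma \ref{tame} with $v=(12\sqrt n)^{-n}$. From now on we use the metric $g'$ and its lift to $\widehat M$. Projection does not increase distances, so the integral in Lemma \ref{tame}, taken over $\widehat M$, is at most $8v$.

Apply Lemma \ref{gauss} and Proposition \ref{morse} to $\widehat M$ with $\kappa=1.1$. This gives an equivariant $\epsilon$-model with $\Omega\subset U_\kappa$. If $\epsilon$ is small, the description of the weights in Lemma \ref{gauss} shows that
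$$\sum_{y\in Y}\nu(y)e^{-4nd'(z,y)}\leq9v\qquad\text{for all }z.$$
By Jensen's inequality, $H(\mu)\leq\log(9v)+4n\,u_\mu(z)$ for all $z$, and so $H(\mu)\leq\log(9v)+4nE(\mu)$. Consequently every $\mu\in\Omega$ satisfies
$$E(\mu)<2\sqrt{n\kappa N(\mu)}\leq\sqrt{\frac{2\kappa}{\pi e}}\cdot\frac{9^{1/3}}{12}\,e^{4E(\mu)}<0.09\,e^{4E(\mu)}.$$
Since $0.09\,e<\frac14$, the function $E$ never equals $\frac14$ on $\Omega$. Thus $\Omega\cap\{E<\frac14\}$ is an invariant union of components of $\Omega$. It contains every $\mu_x$, because $E(\mu_x)<2\epsilon$. So it is again an equivariant $\epsilon$-model.

Proposition \ref{hopf} now gives $UR_{n-1}(M,g')\leq\frac34+5\epsilon$. As $g\leq g'$, we conclude that $UR_{n-1}(M,g)\leq\frac34<r$.
\end{proof}

\begin{thebibliography}{AMMW}

\bibitem[AMMW]{AMMW} Adams, H., M\'emoli, F., Moy, M., Wang, Q., The persistent topology of optimal transport based metric thickenings, arXiv:2109.15061.

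\bibitem[AF]{AF} Andreotti, A., Frankel, T., The Lefschetz theorem on hyperplane sections, Ann. of Math. 69 (1959), 713--717.

\bibitem[B]{B} Bamler, R., Entropy and heat kernel bounds on a Ricci flow background, arXiv:2008.07093.

\bibitem[BCG]{BCG} Besson, G., Courtois, G., Gallot, S., Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, GAFA 5 (1995), 731--799.

\bibitem[CV]{CV} Chodosh, O., Vikman, N., Macroscopic scalar curvature bounds on surfaces, arXiv:2609.00186.

\bibitem[D]{D} Dranishnikov, A., On macroscopic dimension of universal coverings of closed manifolds, Trans. Moscow Math. Soc. 74 (2013), 229--244.

\bibitem[Gr]{Gr} Gromov, M., Filling Riemannian manifolds, J. Differential Geom. 18 (1983), 1--147.

\bibitem[Gu10]{Gu10} Guth, L., Systolic inequalities and minimal hypersurfaces, GAFA 19 (2010), 1688--1692.

\bibitem[Gu17]{Gu17} Guth, L., Volumes of balls in Riemannian manifolds and Uryson width, J. Topol. Anal. 9 (2017), 195--219.

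\bibitem[HN]{HN} Hein, H.-J., Naber, A., New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow, Comm. Pure Appl. Math. 67 (2014), 1543--1561.

\bibitem[I]{I} Isley, B., Macroscopic scalar curvature in high dimensions, arXiv:2608.20522.

\bibitem[K]{K} Katz, M., The filling radius of two-point homogeneous spaces, J. Differential Geom. 18 (1983), 505--511.

\bibitem[LLNR]{LLNR} Liokumovich, Y., Lishak, B., Nabutovsky, A., Rotman, R., Filling metric spaces, Duke Math. J. 171 (2022), 595--632.

\bibitem[N]{N} Nabutovsky, A., Linear bounds for constants in Gromov's systolic inequality and related results, Geom. Topol. 26 (2022), 3123--3142.

\bibitem[Nk]{Nk} Nakamura, K., On isosystolic inequalities for $T^n$, $\mathbb RP^n$, and $M^3$, arXiv:1306.1617.

\bibitem[P]{P} Papasoglu, P., Uryson width and volume, GAFA 30 (2020), 574--587.

\bibitem[Per]{Per} Perelman, G., The entropy formula for the Ricci flow and its geometric applications, arXiv:math/0211159.

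\bibitem[Pe]{Pe} Petrunin, A., Metric geometry on manifolds: two lectures, arXiv:2010.10040.

\bibitem[Wa]{Wa} Wasserman, A., Equivariant differential topology, Topology 8 (1969), 127--150.

\bibitem[W]{W} Wenger, S., A short proof of Gromov's filling inequality, Proc. Amer. Math. Soc. 136 (2008), 2937--2941.

\end{thebibliography}
\end{document}
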